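\documentclass[11pt]{article}

\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\rank}{\mathrm{rank}}
\newcommand{\lev}{\mathrm{lev}}
\newcommand{\sig}{\mathrm{sig}}

\begin{document}

\title{Weak separation versus Borel separation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that two regular languages of infinite trees that can be separated by a Borel set can also be separated by a weak alternating automaton. This holds level by level: a $\Pi^0_n$ separator can be replaced with a weak automaton of index $(0,n)$. The languages themselves need not be Borel. The same is true for simultaneous separation of several languages and for finite levels of the difference hierarchies. For a language and its complement we obtain the conjectures that every Borel regular language is weakly recognizable, and that its weak index matches its Borel rank.
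\end{abstract}

\section{Introduction}

Weak alternating automata are among the most tractable devices for specifying the branching behaviour of a system, so it is natural to ask when they can replace a general tree automaton. A specification often comes with an assumption, and the trees violating the assumption may be accepted or rejected at will. The task is then one of \emph{separation}: given regular languages $L$ and $M$, find a weak automaton accepting all trees in $L$ and no tree in $M$. By an argument of Rabin \cite{rabin70}, spelled out in \cite{hmn}, this is possible for every pair of disjoint B\"uchi languages. Hummel, Michalewski and Niwi\'nski \cite{hmn} found two disjoint co-B\"uchi languages for which it is not. Their proof is topological: weak automata recognize only Borel sets, and no Borel set separates their pair. Separation by deterministic and game automata was studied by Clemente and Skrzypczak \cite{cs}.

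Is topology the only obstacle? This has been asked mostly for a single language, that is, when $M$ is the complement of $L$. Skurczy\'nski \cite{skurcz} found weakly recognizable languages on all finite levels of the Borel hierarchy, and the conjecture that every Borel regular language is weakly recognizable goes back to his work. Duparc and Murlak \cite{dm} showed that weak automata of index $(0,n)$ recognize only $\Pi^0_n$ sets. A second conjecture \cite{dm,murlak} says that every weakly recognizable $\Pi^0_n$ language has such an automaton. For deterministic languages the first conjecture was proved by Niwi\'nski and Walukiewicz \cite{gap}, and the second by Murlak \cite{murlak}. Facchini, Murlak and Skrzypczak \cite{fms} extended these results to game automata. Skrzypczak and Walukiewicz \cite{sw} proved the first conjecture for B\"uchi languages. For arbitrary regular languages, Cavallari, Michalewski and Skrzypczak \cite{cms} matched the class $\Pi^0_2$ with the weak index $(0,2)$.

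We answer the question for all pairs of regular languages and on all levels. If $L$ can be separated from $M$ by a Borel set of any countable rank, then it can be separated by a weak automaton. If the Borel set is in $\Pi^0_n$, the automaton can be chosen of index $(0,n)$. When there is no such automaton, every $\Sigma^0_n$ set reduces continuously to the pair $(L,M)$. Both conjectures are special cases. Note that in the general case the hypothesis does not bound the complexity of any regular language in sight: $L$ and $M$ may lie far beyond the analytic sets, and the given separator need not be regular.

The proof uses a game played along one branch of the input tree, as in \cite{sw,cms}. It descends from the separation games of Wadge and of Louveau and Saint Raymond \cite{lsr}. A position holds an unbounded number of runs, arranged in the manner of Ash's systems \cite{ash} and the true stage method \cite{dsr,dght}. If Eve wins, a retagging argument in the style of Steel \cite{steel} rules out Borel separators. If Adam wins, we label the runs with signatures \cite{ej} measuring his progress, and use a form of Kruskal's theorem \cite{kruskal,nw} to fold his strategy into finitely many positions. These determine a weak separator. Well-quasi-orders have been used to obtain regular separators of languages of finite words in \cite{wsts}.

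\section{Automata}

A \emph{tree} over a finite alphabet $\Sigma$ is a map $t\colon\{0,1\}^*\to\Sigma$. We write $T_\Sigma$ for the set of trees, and $t.v$ for the subtree of $t$ at the node $v$.

A \emph{nondeterministic automaton} $A$ has a finite set of states $Q$, transitions $q\stackrel{a}{\longrightarrow}q_0,q_1$ with $a\in\Sigma$, and a function $\rank\colon Q\to\{0,\ldots,\kappa\}$. Adding a rejecting sink, we assume that each state has a transition over each letter. A \emph{run} on $t$ is a map $\rho\colon\{0,1\}^*\to Q$ such that $\rho(v)\stackrel{t(v)}{\longrightarrow}\rho(v0),\rho(v1)$ for all $v$. It is \emph{accepting} if on each branch the highest rank occurring infinitely often is even. The trees having an accepting run with $\rho(\varepsilon)=q$ form the language $L(A,q)$. Such languages are called \emph{regular}. They are exactly the languages definable in monadic second order logic \cite{rabin69}. Finitely many of them can always be given by states of one automaton.

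A \emph{weak automaton} is an alternating automaton whose states have ranks and are divided between Eve and Adam. In each step the owner of the current state picks a transition over the current letter, which gives a new state and a direction $0$, $1$ or $\varepsilon$. We assume that some transition is always available. Eve wins a play if the highest rank visited at least once is even, and a tree is accepted if she has a winning strategy. A \emph{weak $(\iota,\kappa)$-language} is one recognized by a weak automaton with ranks in $\{\iota,\ldots,\kappa\}$. The weak languages are those definable in weak monadic second order logic \cite{mss}. For $n\geq1$ the weak $(0,n)$-languages include $\emptyset$ and $T_\Sigma$, and are closed under finite unions and intersections. Their complements are weak $(1,n+1)$-languages, and so also weak $(0,n+1)$-languages.

We will need runs that remember the highest rank seen so far. A \emph{marked state} of $A$ is a pair $(q,r)$ with $q\in Q$ and a \emph{mark} $r\in\{-1,0,\ldots,\kappa\}$. Each transition $q\stackrel{a}{\longrightarrow}q_0,q_1$ gives \emph{marked transitions}
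\[(q,r)\stackrel{a}{\longrightarrow}\big(q_0,\max(r,\rank\,q_0)\big),\ \big(q_1,\max(r,\rank\,q_1)\big)\,,\]
and these define \emph{marked runs}. A marked run is \emph{fresh} if its mark at the root is $-1$. Then its mark at any $v\neq\varepsilon$ is the highest rank on the path to $v$, the root excluded.

A \emph{bundle} on $t$ is a finite indexed family $R=(R^i)_{i\in I}$ of marked runs on $t$, not necessarily accepting. We regard $t$ as part of the bundle. We write $R(v)$ for the tuple $(R^i(v))_{i\in I}$, $R.v$ for the induced bundle on $t.v$, and $R|J$ for the subfamily indexed by $J\subseteq I$.

\section{Two Kinds of Separators}

The space $T_\Sigma$ carries the product topology. In any space, $\Sigma^0_1$ is the class of open sets, $\Pi^0_\alpha$ consists of the complements of $\Sigma^0_\alpha$ sets, and for $1<\alpha<\omega_1$ the class $\Sigma^0_\alpha$ consists of countable unions of sets from $\bigcup_{1\leq\beta<\alpha}\Pi^0_\beta$. We use three classical facts about Polish spaces \cite{kechris}. Borel sets have the Baire property. Injective continuous images of Borel sets are Borel (Lusin and Souslin). Games with countably many moves and a Borel winning condition are determined (Martin).

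A set $S$ \emph{separates} $L$ from $M$ if $L\subseteq S$ and $S\cap M=\emptyset$. A weak separator is a Borel separator of the corresponding level:

\begin{theorem}[Duparc, Murlak \cite{dm}; see also \cite{murlak}]\label{thm:easy}
For $n\geq 1$, every weak $(0,n)$-language is in $\Pi^0_n$.
\end{theorem}

It takes no extra work to prove the converse for finite systems of separation constraints, which we now define. A \emph{shape} is a finite rooted tree in which each edge has a \emph{level}, a nonzero countable ordinal, and the levels never decrease along a path leading away from the root. To keep shapes apart from input trees, we call their vertices \emph{tokens} and their root the \emph{head}. For a token $u$ of a shape $c$, we write $c_u$ for the subtree rooted at $u$. If $u$ is not the head, $\lev(u)$ is the level of the edge entering $u$.

A \emph{pattern} in a space $X$ is a shape with a set $L_u\subseteq X$ for each token $u$. A \emph{solution} is a family of sets $S_u\subseteq X$ such that $S_u=\emptyset$ for the head, and
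\[L_u\cap\bigcap_{w\text{ a child of }u}S_w\ \subseteq\ S_u\qquad\text{for every token }u\,.\]
The solution is \emph{Borel} if $S_u\in\Pi^0_{\lev(u)}$ for all tokens other than the head. A pattern in $T_\Sigma$ is \emph{regular} if all $L_u$ are regular. Its solution is \emph{weak} if each $S_u$ is a weak language, of index $(0,\lev(u))$ whenever $\lev(u)$ is finite. By Theorem~\ref{thm:easy}, weak solutions are Borel.

The basic example has a head with the set $M$, and one further token, of level $\alpha$, with the set $L$. A Borel solution of this pattern is simply a $\Pi^0_\alpha$ set separating $L$ from $M$.

From now on we fix a regular pattern $P$, an automaton $A$, and states $q_u$ such that $L_u=L(A,q_u)$.

\section{The Token Game}

In the game below Eve builds a tree, and each token holds a run that she may be asked to complete. The head holds the run she is currently working on. An edge of level $k$ lets Adam send her back to an earlier run. He may keep the option of undoing this, but only on a level lower than $k$.

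There are two kinds of \emph{operations} on a shape $c$. The \emph{stay} produces a copy of $c$. A \emph{jump} $(u,j)$ is given by a child $u$ of the head and an ordinal $0\leq j<k$, where $k=\lev(u)$. It produces a copy of $c_u$, whose root is the new head, with the following attached to this head:
\begin{itemize}
\item for each child $w$ of the old head with $\lev(w)<k$, a copy of $c_w$, by an edge of level $\lev(w)$;
\item if $j>0$, a copy of $c^{\geq j}$, by an edge of level $j$. Here $c^{\geq j}$ is $c$ without the subtrees $c_w$ for the children $w$ of the head with $\lev(w)<j$.
\end{itemize}
The result is a shape. Each of its tokens is a copy of a token of $c$, called its \emph{source}. The \emph{level} of this jump is $k$. The level of a stay is $\infty$, greater than all ordinals.

An \emph{embedding} of a shape $c'$ in a shape $c$ is a map $h$ on tokens, not necessarily injective, which sends the head to the head and has the following property: whenever $w$ is a child of $u$, the token $h(w)$ is a proper descendant of $h(u)$, and all edges between them have level at least $\lev(w)$. Embeddings compose.

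A \emph{history} is a sequence of shapes $c_0,c_1,\ldots$ together with, for each $n$, an operation on $c_n$ and an embedding of $c_{n+1}$ in its result. The source of a token of $c_{n+1}$ is the source of its image. In the game all these embeddings will be identities. Others appear only when we fold Adam's strategy. A \emph{thread} of a history is a sequence of tokens $u_n\in c_n$ such that $u_n$ is the source of $u_{n+1}$ for all $n$, and $u_n$ is the head for infinitely many $n$.

Each token in a history gets a \emph{date}. The head of $c_n$ has date $n$. The other tokens of $c_0$ have distinct negative dates, decreasing away from the head. The other tokens of $c_{n+1}$ inherit the dates of their sources. Thus in every $c_n$ the dates strictly decrease away from the head.

\begin{lemma}[Thread Lemma]\label{lem:thread}
A history has at most one thread. If only finitely many levels occur in the history, it has exactly one.
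\end{lemma}

\begin{proof}
For $n\geq1$ let $k_n$ be the level of the operation leading to $c_n$, and let $\pi(n)<n$ be the date of the source of the head of $c_n$. For an ordinal $i\geq1$ and a token $u$, let $D_i(u)$ be the set of dates of the proper descendants of $u$ reached through edges of level at least $i$. For a date $s$ put $D_i(s)=D_i(u)$, where $u$ is the first token to get this date. All elements of $D_i(s)$ are smaller than $s$. For a token other than the head, the set $D_i$ is contained in that of its source, so $D_i(u)\subseteq D_i(s)$ for every token $u$ with date $s$. The definition of the operations now gives
\begin{align}
D_i(n)&\subseteq D_i(\pi(n)) &&\text{if } k_n\leq i\,,\label{eq:one}\\
D_i(n)&\subseteq D_i(n-1)\cup\{n-1\} &&\text{if } k_n\geq i\,,\label{eq:two}\\
\pi(n)&\in D_i(n-1) &&\text{if } i\leq k_n<\infty\,.\label{eq:three}
\end{align}

For $n\geq1$ put $\pi_i(n)=\pi(n)$ if $k_n<i$, and $\pi_i(n)=n-1$ otherwise. The \emph{$i$-ancestors} of $n$ are the non-negative numbers among $\pi_i(n),\pi_i(\pi_i(n)),\ldots$, as far as these are defined. By \eqref{eq:one}, \eqref{eq:two} and induction on $n$, each non-negative element of $D_i(n)$ is both an $i$-ancestor and an $(i+1)$-ancestor of $n$. Together with \eqref{eq:three}, this shows that for $i<i'$ every $i'$-ancestor of $n$ is an $i$-ancestor of $n$.

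An \emph{$i$-chain} is an infinite set of natural numbers $n_0<n_1<\ldots$ such that $\pi_i(n_{l+1})=n_l$ and $n_0$ has no $i$-ancestors. The only $1$-chain is $\omega$, and for $i<i'$ each $i'$-chain is contained in an $i$-chain. If $i$ exceeds the levels of all jumps, then $\pi_i=\pi$, and the threads correspond bijectively to the $i$-chains: a thread gives the set of times at which it is the head.

We claim that each $i$-chain $C$ contains exactly one $(i+1)$-chain. Let $n<n'$ be consecutive elements of $C$. If $k_{n'}\neq i$, then $\pi_{i+1}(n')=\pi_i(n')=n$. If $k_{n'}=i$, then $n=n'-1$ and $\pi_{i+1}(n')\in D_i(n)$. In both cases each $(i+1)$-ancestor of $n'$ is $n$ or an $(i+1)$-ancestor of $n$. Hence an element of an $(i+1)$-chain contained in $C$ is an $(i+1)$-ancestor of \emph{all} later elements of $C$. It follows that there is at most one such chain.

To see that there is one, note that $D_i(n')\subseteq D_i(n)\cup\{n\}$ by \eqref{eq:one} and \eqref{eq:two}. If $k_{n'}=i$, the date $s=\pi_{i+1}(n')$ is smaller than $n$, and $s\notin D_i(n')$ by \eqref{eq:one}. So $s\notin D_i(n'')$ for all $n''\geq n'$ in $C$, and no element of $C$ above $n'$ is sent to $s$ by $\pi_{i+1}$. Thus $\pi_{i+1}$ is finite-to-one on $C$, and its values there lie in $C$ or among the finitely many negative dates. K\"onig's lemma gives an $(i+1)$-chain in $C$.

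Now we show by induction that there is at most one $i$-chain for every $i$. The claim gives the successor step. Let $C,C'$ be $\lambda$-chains for a limit ordinal $\lambda$, and take $n<n'$ in $C\cup C'$. For every $i<\lambda$ both numbers lie in the unique $i$-chain, so $n$ is an $i$-ancestor of $n'$. For large enough $i<\lambda$, the maps $\pi_i$ and $\pi_\lambda$ agree on $\{1,\ldots,n'\}$. So $n$ is a $\lambda$-ancestor of $n'$, and consequently $C=C'$.

Finally, if only finitely many levels occur, we can rename them to $1,\ldots,N$ preserving their order. Applying the claim $N$ times we get an $(N+1)$-chain, and hence a thread.
\end{proof}

A \emph{configuration} is a shape with a marked state on each token. The game $G(P)$ starts in the shape of $P$, with $(q_u,-1)$ on each token $u$. A round has three steps.
\begin{enumerate}
\item Eve picks a letter $a$ and, for each token, a marked transition over $a$ from its marked state.
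\item Adam picks a direction $d\in\{0,1\}$, and every token takes the marked state that its transition sends in this direction.
\item Adam performs an operation, and each token inherits the marked state of its source. The new head \emph{emits} its mark, which is then reset to $-1$.
\end{enumerate}
A play gives a history. Its thread is \emph{accepting} if the highest number that it emits infinitely often is even. The emitted numbers are the highest ranks in consecutive nonempty segments of the sequence of states on the thread, so this says that this sequence satisfies the parity condition. Eve wins if the play has an accepting thread.

Each player has countably many moves, and always at least one. The pairs consisting of a play and its accepting thread form a Borel set, on which the projection to plays is injective by Lemma~\ref{lem:thread}. So the winning condition is Borel, and $G(P)$ is determined.

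\section{The Hard Case}

In this section we show that if Eve wins, then $P$ has no Borel solution. The reason lies in the operations alone.

A \emph{schedule} is a finite or infinite sequence of operations that can be performed one after another, starting from the shape of $P$. The infinite schedules form a Polish space $X$. For a token $u$ of $P$, let $X_u$ be the set of infinite schedules whose history has a thread starting in $u$. By Lemma~\ref{lem:thread} and the Lusin--Souslin theorem, these sets are disjoint and Borel.

\begin{proposition}\label{prop:generic}
The pattern in $X$ with the shape of $P$ and the sets $X_u$ has no Borel solution.
\end{proposition}

\begin{proof}
A \emph{condition} is a finite schedule or a token of $P$, where we identify the head of $P$ with the empty schedule. In the history of a finite schedule $\tau$ each date names a condition: a date $n\geq0$ names the prefix of $\tau$ of length $n$, and a negative date names a token of $P$. A nonempty schedule $\tau$ \emph{directly refines} the condition named by the date of the source of its last head. \emph{Refinement} is the transitive closure of this relation.

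Every condition has a direct refinement. For a schedule, append a stay. For a token $u$ of $P$ other than the head, jump successively along the path from the head to $u$.

Let $Y$ be the Polish space of sequences $y=(\sigma_0,\sigma_1,\ldots)$ in which $\sigma_0$ is a token of $P$ and $\sigma_{l+1}$ directly refines $\sigma_l$. The sets $Y_\sigma$ of sequences passing through a condition $\sigma$ are nonempty and form a basis. The schedules $\sigma_1,\sigma_2,\ldots$ extend one another, and their union $x(y)$ belongs to $X_{\sigma_0}$. The map $y\mapsto x(y)$ is continuous. We say that $\sigma$ \emph{forces} a Borel set $S\subseteq X$ if $x(y)\in S$ for comeagre many $y\in Y_\sigma$. Forcing is inherited by refinements, it is closed under finite intersections, and no condition forces $\emptyset$.

For a finite schedule $\tau$, consider the edges leaving its last head. Let $N(\tau)$ be the set of pairs $(k,\sigma)$ such that one of these edges has level $k$ and ends in a token whose date names $\sigma$. For a token $\tau$ of $P$, use the edges leaving $\tau$ in $P$. Superscripts $<k$ and $\geq k$ select the pairs with the indicated levels.

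\medskip\noindent\emph{Claim 1. If $\tau$ refines $\sigma$, then $N(\sigma)\subseteq N(\tau)$.}

A stay does not change $N$. Let $\tau'$ be $\tau$ followed by a jump $(u,j)$ along an edge $(k,\sigma)\in N(\tau)$. A former head attached by an edge of level $k$ keeps exactly its children of level at least $k$, and its later copies keep both this level and these children. Therefore
\[N(\tau')=N(\sigma)^{\geq k}\cup N(\tau)^{<k}\cup\{(j,\tau)\}\,,\]
the last pair being omitted if $j=0$. We prove by induction on the length of the schedule that
\begin{equation}\label{eq:inv}
(k,\sigma)\in N(\tau)\quad\Longrightarrow\quad N(\sigma)^{<k}\subseteq N(\tau)\,.
\end{equation}
If $\tau$ is a token of $P$, then $N(\sigma)^{<k}$ is empty. In the step from $\tau$ to $\tau'$ as above, \eqref{eq:inv} for $\tau$ gives $N(\sigma)\subseteq N(\tau')$, which is the inclusion needed for the claim. Now take $(k',\sigma')\in N(\tau')$. If this pair comes from $N(\sigma)$, then $N(\sigma')^{<k'}\subseteq N(\sigma)$ by \eqref{eq:inv} for $\sigma$. If it comes from $N(\tau)^{<k}$ or equals $(j,\tau)$, then $N(\sigma')^{<k'}\subseteq N(\tau)^{<k}$. Both $N(\sigma)$ and $N(\tau)^{<k}$ are contained in $N(\tau')$, so \eqref{eq:inv} holds for $\tau'$.

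\medskip\noindent\emph{Claim 2. If $(k,\sigma)\in N(\tau)$ and $\sigma$ forces a $\Pi^0_k$ set $S$, then $\tau$ forces $S$.}

We use induction on $k$. Suppose that $\tau$ does not force $S$. We choose a schedule $\tau'$ refining $\tau$, an ordinal $j<k$, and a set $S'$ disjoint from $S$. If $k=1$, let $j=0$ and $S'=X\setminus S$. This set is open and contains $x(y)$ for some $y\in Y_\tau$, so we can take $\tau'$ all of whose infinite extensions are in $S'$. If $k>1$, then $X\setminus S$ is a countable union of sets from classes $\Pi^0_j$ with $1\leq j<k$. By the Baire property, some $\tau'$ refining $\tau$ forces one of them, say $S'\in\Pi^0_j$.

By Claim 1, $(k,\sigma)\in N(\tau')$. Let $\tau''$ be $\tau'$ followed by the jump $(u,j)$ along this edge. Then $\tau''$ refines $\sigma$, so it forces $S$. It also forces $S'$. For $k=1$ this is because it extends $\tau'$. For $k>1$ it follows from the induction hypothesis, as $(j,\tau')\in N(\tau'')$. This contradiction proves the claim.

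\medskip
Suppose now that $(S_u)$ is a Borel solution. We show, starting from the leaves, that each token $u$ of $P$ forces $S_u$. Each child $w$ of $u$ forces $S_w$, so by Claim 2 the token $u$ forces $S_w$ too. Moreover $u$ forces $X_u$, and so it forces $S_u$. Thus the head forces $\emptyset$, which is impossible.
\end{proof}

\begin{proposition}\label{prop:eve}
If Eve wins $G(P)$, there is a continuous $F\colon X\to T_\Sigma$ such that $F(X_u)\subseteq L_u$ for all $u$. Consequently, $P$ has no Borel solution.
\end{proposition}

\begin{proof}
Fix a winning strategy for Eve. For $x\in X$ and $v\in\{0,1\}^n$, let Adam play the directions $v$ and the first $n$ operations of $x$, and let $F(x)(v)$ be the letter that Eve picks next. The map $F$ is continuous.

Let $x\in X_u$, with the thread $u_0,u_1,\ldots$. The shapes and the thread do not depend on the directions. Define $\rho(v)$ as the state of $u_n$ after the $n$ rounds just described. Then $\rho$ is a run on $F(x)$ starting in $q_u$. Each branch gives a play won by Eve, in which $u_0,u_1,\ldots$ is the only thread. Hence $\rho$ is accepting, and $F(x)\in L_u$.

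If $(S_u)$ were a Borel solution of $P$, the sets $F^{-1}(S_u)$ would contradict Proposition~\ref{prop:generic}.
\end{proof}

\section{The Weak Suffice}

It remains to turn a winning strategy of Adam into a weak solution. We first describe the candidates, which play the role of the approximations in Rabin's argument \cite{rabin70,hmn}. They depend on a number $m\geq1$, to be read off Adam's strategy later.

We define relations $\preceq_k$ on trees, for $0\leq k<\omega$, and relations $\sqsubseteq_k$ on bundles with a common index set, for $1\leq k<\omega$. The relation $\preceq_0$ holds between any two trees. For $k\geq1$:
\begin{itemize}
\item for bundles $R$ on $t$ and $R'$ on $t'$, we put $R'\sqsubseteq_k R$ if for each node $v'$ there is a node $v$ such that $R'(v')=R(v)$ and $t'.v'\preceq_{k-1}t.v$;
\item $t\preceq_k t'$ if for each bundle $R$ on $t$ with at most $m$ components there is a bundle $R'$ on $t'$ such that $R'(\varepsilon)=R(\varepsilon)$ and $R'\sqsubseteq_k R$.
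\end{itemize}
By induction on $k$, these relations are reflexive and transitive, and those for $k+1$ imply those for $k$. We always have $R.v\sqsubseteq_k R$. The relation $\sqsubseteq_k$ is preserved when the same components are dropped or duplicated on both sides.

\begin{lemma}\label{lem:weak}
For $k\geq1$, every language closed upwards under $\preceq_k$ is a weak $(0,k)$-language.
\end{lemma}

\begin{proof}
We show by induction on $k$ also that there are only finitely many such languages, which is clear for $k=0$. Let $k\geq1$, and let $R$ be a bundle on $t$ indexed by $\{1,\ldots,l\}$ with $l\leq m$. For an $l$-tuple $z$ of marked states, let
\[H_z=\{t''\colon t''\preceq_{k-1}t.v\text{ for some }v\text{ with }R(v)=z\}\,.\]
The complement of $H_z$ is closed upwards under $\preceq_{k-1}$. So there are finitely many possibilities for $H_z$, and each is a weak $(0,k)$-language. (For $k=1$ it is $\emptyset$ or $T_\Sigma$.)

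Let $K(R)$ be the set of trees $t'$ having a bundle $R'$ such that $R'(\varepsilon)=R(\varepsilon)$ and $t'.v'\in H_{R'(v')}$ for all $v'$. This set depends only on $R(\varepsilon)$ and the family $(H_z)$, so there are finitely many sets $K(R)$. By definition $\{t'\colon t\preceq_k t'\}$ is the intersection of the sets $K(R)$ over all such bundles $R$ on $t$. Hence every upward closed language is a union of intersections of members of one finite family.

It remains to recognize $K(R)$. In states of rank $0$ the automaton stores a tuple $z$, initially $R(\varepsilon)$. Adam may start the weak $(0,k)$-automaton for $H_z$ in the current node. If he does not, Eve picks marked transitions over the current letter for all components of $z$, and Adam picks a direction. A winning strategy of Eve amounts to a bundle $R'$ as required.
\end{proof}

The next lemma shows that trees related by these preorders let Eve play well, as long as the configurations stay small. Let $c$ be a configuration with finite levels. A \emph{realization} of $c$ gives for each token $u$ a bundle $R_u$, on some tree $t_u$, indexed by the tokens of $c_u$, such that
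\begin{itemize}
\item[(R1)] the component $R_u^u$ is fresh, and its underlying run is accepting;
\item[(R2)] $R_u|c_w\sqsubseteq_{\lev(w)}R_w$ for each child $w$ of $u$;
\item[(R3)] if $u$ is the head, then $R_u(\varepsilon)$ is the tuple of marked states of $c$.
\end{itemize}
We say that $u$ \emph{carries} the accepting run in (R1).

\begin{lemma}\label{lem:round}
Let $c$ be a configuration with a realization.
\begin{enumerate}
\item If $c'$ embeds in $c$ preserving marked states, then $c'$ has a realization in which every token carries the same run as its image.
\item If $c$ has at most $m$ tokens, then Eve has a move such that, whatever Adam replies, the next configuration has a realization with the following properties. Each token other than the head carries the same run as its source. If the source of the head carries $\rho$, then the head carries $\rho.v$ for some $v\neq\varepsilon$, and it emits the highest rank of $\rho$ on the path to $v$, the root excluded.
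\end{enumerate}
\end{lemma}

\begin{proof}
(1) Given an embedding $h$, assign to $u$ the bundle $(R_{h(u)}^{h(w)})_{w\in c'_u}$. Conditions (R1) and (R3) are clear. For (R2), apply transitivity along the path from $h(u)$ to $h(w)$, whose levels are all at least $\lev(w)$.

(2) Let $R$ be the bundle of the head, and $t$ its tree. Eve plays the letter $t(\varepsilon)$ and the marked transitions used by $R$ at the root. When Adam picks $d$, the marked states become $R(d)$, and no mark is $-1$. After the operation, give each token other than the head the bundle of its source, restricted to $c^{\geq j}$ in the case of the copy of the old head. This preserves (R1) and (R2) for these tokens, so we only need a bundle for the new head.

After a stay take $v=d$ and the bundle $R.d$, with the marks of the head's component recomputed to make it fresh. Condition (R2) follows from $R.d\sqsubseteq_k R$, which holds for all $k$.

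Consider a jump $(u,j)$ of level $k$. Since $R|c_u\sqsubseteq_k R_u$, there is a node $v$ such that
\[R_u(v)=(R|c_u)(d)\qquad\text{and}\qquad t.d\preceq_{k-1}t_u.v\,.\]
The emitted number is thus the mark of the fresh run $R_u^u$ at $v$. It is not $-1$, so $v\neq\varepsilon$. The new bundle will be on $t_u.v$. For the copy of $c_u$ use $R_u.v$, again making the component of the head fresh. As before, (R2) holds for the children inherited from $u$. If $k=1$ there are no other children.

If $k>1$, apply $t.d\preceq_{k-1}t_u.v$ to the bundle $R.d$, which has at most $m$ components. We get a bundle $R'$ on $t_u.v$ with $R'(\varepsilon)=R(d)$ and $R'\sqsubseteq_{k-1}R.d\sqsubseteq_{k-1}R$. For each remaining token use the component of $R'$ indexed by its source. For a child $w$ of the old head with $\lev(w)\leq k-1$ we have
\[R'|c_w\ \sqsubseteq_{\lev(w)}\ R|c_w\ \sqsubseteq_{\lev(w)}\ R_w\,.\]
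If $j>0$, we have $R'|c^{\geq j}\sqsubseteq_j R|c^{\geq j}$, because $j\leq k-1$. This proves (R2). Conditions (R1) and (R3) hold by construction.
\end{proof}

Adam's strategy may use arbitrarily large configurations and infinitely many levels. We cut it down with a variant of Kruskal's theorem, proved by the argument of Nash-Williams \cite{nw}. Recall that a quasi-order is a \emph{well-quasi-order} (wqo) if it has no \emph{bad sequence}, that is, no infinite sequence in which $a_i\not\leq a_j$ for all $i<j$. Finite products of wqos are wqos, and by Higman's lemma so are finite words over a wqo, ordered by domination along a subsequence. Consider shapes whose tokens are labelled with elements of a fixed wqo. Write $c\leq c'$ if some embedding of $c$ in $c'$ sends each token to a token with a greater or equal label.

\begin{lemma}\label{lem:wqo}
The relation $\leq$ is a wqo.
\end{lemma}

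\begin{proof}
Put $c\leq^* c'$ if $c\leq c'_u$ for some token $u$. Both relations are quasi-orders. The \emph{parts} of $c$ are the shapes $c_w$ for the children $w$ of its head.

Suppose that in a sequence of shapes all parts come from a set on which $\leq^*$ is a wqo. Describe each shape $c$ by the label of its head and a word listing the pairs $(\lev(w),c_w)$ for the children of the head. By Higman's lemma, the description of some $c$ is dominated by that of a later $c'$. In particular, for each child $w$ of the head of $c$ there is a child $w'$ of the head of $c'$, and a token $u$ in $c'_{w'}$, such that $\lev(w)\leq\lev(w')$ and $c_w\leq c'_u$. Levels do not decrease along paths, so all edges between the head of $c'$ and $u$ have level at least $\lev(w)$. Hence $c\leq c'$.

It is thus enough to show that $\leq^*$ is a wqo. If it is not, choose a bad sequence $c^0,c^1,\ldots$ in which each $c^n$ has as few tokens as possible, given the preceding terms. The parts of its terms are well-quasi-ordered by $\leq^*$. Indeed, otherwise there is a bad sequence $b^0,b^1,\ldots$ with $b^l$ a part of $c^{n_l}$ and $n_0<n_1<\ldots$. Since $b^l\leq^* c^{n_l}$, the sequence $c^0,\ldots,c^{n_0-1},b^0,b^1,\ldots$ is bad, contrary to the choice of $c^{n_0}$. Now the previous paragraph shows that $c^0,c^1,\ldots$ is not bad, a contradiction.
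\end{proof}

\begin{proposition}\label{prop:adam}
If Adam wins $G(P)$, then $P$ has a weak solution.
\end{proposition}

\begin{proof}
Fix a winning strategy for Adam. A \emph{position} is a finite sequence of complete rounds consistent with it. Its tokens are those of its last configuration.

\medskip\noindent\emph{Signatures.} Let $e\leq\kappa$ be even. For tokens $u,u'$ of positions $p,p'$, write $(p,u)\succ_e(p',u')$ if $p'$ properly extends $p$, following the sources back from $u'$ leads to $u$, and the highest number emitted by this line of tokens in the added rounds is $e$. An infinite descending sequence for $\succ_e$ would give a play consistent with the strategy and having an accepting thread. So $\succ_e$ is well-founded. Let $\sig_e(p,u)$ be the ordinal rank of $(p,u)$ in this relation. If $p'$ extends $p$ by one round and $u$ is the source of $u'$, then
\begin{equation}\label{eq:sig}
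\begin{aligned}
\sig_e(p',u')&\leq\sig_e(p,u)&&\text{unless $u'$ emits a number greater than $e$,}\\
\sig_e(p',u')&<\sig_e(p,u)&&\text{if $u'$ emits $e$.}
\end{aligned}
\end{equation}

\medskip\noindent\emph{A finite basis.} Label each token of each position with its marked state and all its signatures. Compare marked states by equality, and signatures coordinatewise. This is a wqo. By Lemma~\ref{lem:wqo} there is a finite set $B$ of positions such that for every position $p'$ the labelled shape of some $p\in B$ is below that of $p'$ in the order $\leq$. Add the initial position to $B$.

Let $m$ be the largest number of tokens of a position in $B$. Eve has finitely many moves in each round, so only finitely many levels occur in the configurations of the positions in $B$ and of their one-round extensions. Rename these levels to positive integers, preserving their order and leaving the finite ones unchanged. This affects neither operations nor embeddings. In the rest of the proof we use the new names.

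\medskip\noindent\emph{The solution.} Starting from the leaves of $P$, for each token $u$ other than the head define $S_u$ as the upward closure under $\preceq_{\lev(u)}$ of
\[L'_u=L_u\cap\bigcap_{w\text{ a child of }u}S_w\,.\]
By Lemma~\ref{lem:weak} these sets give a weak solution, provided that $L'_u$ is empty for the head.

Suppose it is not. Starting from the head, choose trees $t_u\in L'_u$ such that $t_w\preceq_{\lev(w)}t_u$ whenever $w$ is a child of $u$. Then, starting from the leaves, build a bundle $R_u$ on $t_u$ as follows. Its component $u$ is a fresh accepting run from $q_u$. For each child $w$, its components in $c_w$ are obtained by applying $t_w\preceq_{\lev(w)}t_u$ to $R_w$. This is a realization of the initial configuration.

We now construct positions $p_0,p_1,\ldots$ in $B$, with realizations of their configurations. Let $p_0$ be the initial position. Given $p_n$, let Eve move as in Lemma~\ref{lem:round}(2), and let Adam reply according to his strategy. This gives a position $p'_n$ with a realization. Choose $p_{n+1}\in B$ whose labelled shape embeds in that of $p'_n$, and realize it by Lemma~\ref{lem:round}(1).

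The shapes of $p_0,p_1,\ldots$ form a history with finitely many levels. By Lemma~\ref{lem:thread} it has a thread $u_0,u_1,\ldots$. By Lemma~\ref{lem:round}, the numbers emitted along this thread are the highest ranks in consecutive nonempty segments of one branch of the accepting run carried by $u_0$. So the highest number emitted infinitely often is some even $e$, and from some point on nothing greater is emitted. From that point on $\sig_e(p_n,u_n)$ never increases: neither in the round from $p_n$ to $p'_n$, by \eqref{eq:sig}, nor in the passage from $p'_n$ to $p_{n+1}$, by the choice of the embedding. It strictly decreases whenever $e$ is emitted. We have obtained an infinite descending sequence of ordinals, a contradiction.
\end{proof}

Since $G(P)$ is determined, Propositions~\ref{prop:eve} and~\ref{prop:adam}, together with Theorem~\ref{thm:easy}, give the following.

\begin{theorem}\label{thm:pattern}
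A regular pattern has a Borel solution if and only if it has a weak solution. \qed
\end{theorem}

For two languages we can add a description of the remaining case. Call a pair $(L,M)$ \emph{$\mathcal C$-hard} if for each set $C\subseteq\{0,1\}^\omega$ in the class $\mathcal C$ some continuous function maps $C$ into $L$ and the complement of $C$ into $M$.

\begin{theorem}[Separation Theorem]\label{thm:main}
Let $L$ and $M$ be regular tree languages. For each $n\geq1$ the following are equivalent:
\begin{enumerate}
\item a $\Pi^0_n$ set separates $L$ from $M$;
\item a weak $(0,n)$-language separates $L$ from $M$;
\item the pair $(L,M)$ is not $\Sigma^0_n$-hard.
\end{enumerate}
Likewise, a Borel set separates $L$ from $M$ iff a weak language does, iff $(L,M)$ is not hard for the class of all Borel sets.
\end{theorem}

\begin{proof}
Let $P$ be the two-token pattern for $L$, $M$ and a level $\alpha$. Theorem~\ref{thm:pattern} gives the equivalences between the two kinds of separators. A pair with a $\Pi^0_\alpha$ separator is not $\Sigma^0_\alpha$-hard, because $\Sigma^0_\alpha\not\subseteq\Pi^0_\alpha$. It remains to show that a pair with no $\Pi^0_\alpha$ separator is $\Sigma^0_\alpha$-hard.

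In this case Eve wins $G(P)$. Write $X_L,X_M$ for the sets $X_u$ of the two tokens. By Proposition~\ref{prop:eve} it suffices to show that $(X_L,X_M)$ is $\Sigma^0_\alpha$-hard, which we do by Wadge's argument. Given $C\in\Sigma^0_\alpha$, let two players alternately build $z\in\{0,1\}^\omega$ and $x\in X$. The second player wins if $z\in C$ and $x\in X_L$, or $z\notin C$ and $x\in X_M$. This game is Borel. A winning strategy of the first player would give a continuous map $g\colon X\to\{0,1\}^\omega$ such that the complement of $g^{-1}(C)$ separates $X_L$ from $X_M$, contrary to Proposition~\ref{prop:generic}. So the second player has a winning strategy, and it defines the required reduction.
\end{proof}

Taking for $M$ the complement of $L$, we obtain the two conjectures.

\begin{corollary}
A regular tree language is Borel iff it is weakly recognizable. For $n\geq1$, it is in $\Pi^0_n$ iff it is a weak $(0,n)$-language, and it is in $\Sigma^0_n$ iff it is a weak $(1,n+1)$-language. \qed
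\end{corollary}

Other patterns give further forms of separation. For sets $S_1,\ldots,S_r$, let $\mathrm{Diff}(S_1,\ldots,S_r)$ be the set of trees $t$ for which the largest $i\in\{0,\ldots,r\}$ with $t\in S_1\cap\ldots\cap S_i$ is odd. By a theorem of Hausdorff, every Boolean combination of $\Pi^0_n$ sets has this form with $S_i\in\Pi^0_n$.

\begin{corollary}
Let $n,r\geq1$, and let $L,M,L_1,\ldots,L_r$ be regular.
\begin{enumerate}
\item If $L_1,\ldots,L_r$ have Borel (resp.\ $\Pi^0_n$) supersets with empty intersection, then they have weak (resp.\ weak $(0,n)$) supersets with empty intersection.
\item If $\mathrm{Diff}(S_1,\ldots,S_r)$ separates $L$ from $M$ for some $\Pi^0_n$ sets $S_i$, then it does so for some weak $(0,n)$-languages $S_i$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), apply Theorem~\ref{thm:pattern} to a head with the set $T_\Sigma$ and $r$ children with the sets $L_i$. For (2), take a path of $r+1$ tokens with all levels equal to $n$, and with the sets $L,M,L,M,\ldots$ listed from the leaf to the head. If $\mathrm{Diff}(S_1,\ldots,S_r)$ separates $L$ from $M$, then the sets $S_1\cap\ldots\cap S_i$ for $i=1,\ldots,r$ give a solution. Conversely, for any solution $S_1,\ldots,S_r,\emptyset$ the set $\mathrm{Diff}(S_1,\ldots,S_r)$ is a separator.
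\end{proof}

Because $L$ and $M$ are arbitrary, the Separation Theorem also says something about single languages beyond the Borel hierarchy. Fix regular languages $K_1,\ldots,K_r$. Let $t^K$ be the tree $t$ with each node $v$ additionally labelled by $\{i\colon t.v\in K_i\}$. The \emph{$K$-topology} on $T_\Sigma$ is obtained from the usual one by declaring all sets $\{t\colon t.v\in K_i\}$ clopen.

\begin{corollary}
A regular language $L$ is Borel (resp.\ $\Pi^0_n$) in the $K$-topology iff $L=\{t\colon t^K\in W\}$ for a weak language (resp.\ a weak $(0,n)$-language) $W$.
\end{corollary}

\begin{proof}
The $\Pi^0_\alpha$ sets of the $K$-topology are exactly the preimages of $\Pi^0_\alpha$ sets under $t\mapsto t^K$. The languages $\{t^K\colon t\in L\}$ and $\{t^K\colon t\notin L\}$ are definable in monadic second order logic, so Theorem~\ref{thm:main} applies to them.
\end{proof}

Finally, Borel separability and $\Pi^0_n$ separability of regular languages are semi-decidable: one can enumerate weak automata and test each of them by Rabin's theorem \cite{rabin69}. This search finds a weak separator whenever a topological one exists. Our proof gives no bound on the number $m$, so it does not give a decision procedure.

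\end{document}
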